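\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\aff}{\mathrm{aff}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{ex}{Example}

\title[Maximal groups of birational transformations]{Varieties whose connected
groups of birational transformations lie in maximal ones}
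\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E07; Secondary: 14L30, 14G17, 14J50}
\keywords{Cremona group, maximal algebraic subgroups, ruled varieties, affine
bundles, positive characteristic}

\begin{document}
\begin{abstract}
Let $X$ be a variety over an algebraically closed field of any characteristic.
We prove that every connected algebraic subgroup of $\Bir(X)$ is contained in a
maximal one if and only if $X$ is not ruled or $X$ is rational of dimension at
most three. The proof rests on the fibrations by orbits of normal unipotent
subgroups and uses no classification of threefolds or of groups acting on them.
\end{abstract}

\maketitle

\section{Introduction}

The study of connected algebraic groups of birational transformations starts
with Enriques~\cite{enr}, who found the maximal such groups of the plane. The
corresponding list for complex projective three-space is due to
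Umemura~\cite{ume}. These lists account for all connected groups, and not only
for the maximal ones, because $\PP^2$ and $\PP^3$ have the following property:
\begin{itemize}
\item[(M)] every connected algebraic subgroup of $\Bir(X)$ is contained in a
maximal connected algebraic subgroup.
\end{itemize}
This is not automatic, since such subgroups can have arbitrarily large
dimension. Blanc asked whether (M) holds for all $\PP^n$ (see~\cite{ffz}), and
the same question has been studied for other varieties. It is known that (M)
\begin{itemize}
\item holds for $\PP^3$ in characteristic zero, by Umemura and by Blanc, Fanelli
and Terpereau~\cite{bft};
\item fails for $C\times\PP^1$, where $C$ is a curve of positive genus, by
Fong~\cite{fong}, and for $C\times\PP^n$ in characteristic zero, by Fong and
Zikas~\cite{fz};
\item fails for complex $\PP^n$ with $n\ge5$, by Fanelli, Floris and
Zimmermann~\cite{ffz}, and for complex $\PP^4$ and various products
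$Y\times\PP^1$, by Koll\'ar~\cite{kol}.
\end{itemize}

Here we answer the question for all varieties and in all characteristics:
\emph{property \textup{(M)} holds if and only if $X$ is not ruled, or $X$ is
rational and $\dim X\le3$.} Three parts of this statement are new: the failure
of (M) for every irrational ruled variety, its failure for $\PP^n$, $n\ge4$,
without restriction on the characteristic, and its validity for $\PP^3$ in
positive characteristic. The last part takes most of the work. We represent a
non-reductive group as a group of automorphisms of an affine bundle over a curve
or a surface, and enlarge it until the dimension of all larger groups can be
bounded. Describing an imprimitive group by a bundle, a module of its sections
and a cohomology class is an old technique; see~\cite{ume}, and~\cite{dou} for
its infinitesimal form.

In characteristic zero, (M) for $\PP^3$ was obtained as a consequence of the
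classification, and it is remarked in~\cite{bft} that a direct proof appears
hard. In characteristic $p\ge3$, Blanc and Terpereau~\cite{bt} have recently
treated automorphism groups of $\PP^1$-bundles over rational surfaces and their
maximality among groups of this kind. They point out that the passage to
$\Bir(\PP^3)$ is obstructed by the lack of equivariant resolution and of an
equivariant Sarkisov program for threefolds. Our argument needs neither and
includes $p=2$. It does not produce the list of maximal subgroups. As for
$n\ge4$, the method of~\cite{kol} works in any characteristic, but its examples
in $\Bir(\PP^4)$ depend on knowing that certain subgroups of $\Bir(\PP^3)$ are
maximal. We use one of Koll\'ar's constructions and replace this input by a
fixed point argument.

Section~\ref{s:gen} collects general facts and contains the statement of the
theorem. Section~\ref{s:neg} proves its negative part. In Section~\ref{s:aff} we
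study equivariant affine bundles, and in Section~\ref{s:coh} we make the
cohomological computation needed for bundles over Hirzebruch surfaces.
Section~\ref{s:three} deals with rational threefolds and completes the proof.

\section{Connected groups of birational transformations}\label{s:gen}

\subsection{Notation and known results}
The ground field $k$ is algebraically closed of characteristic $p\ge0$. For
$p=0$ the words ``a power of $p$'' mean the number $1$. Varieties are
irreducible and algebraic groups are smooth. We fix a variety $X$ of dimension
$n$ and put $F=k(X)$. It is \emph{ruled} if it is birational to $Y\times\PP^1$
for some $Y$. We write $\Theta$ for tangent bundles, $\Tot\cE$ for the total
space of a vector bundle, and $R_u$ for the unipotent radical.

\begin{df}
A \emph{group on $X$} is a connected algebraic subgroup of $\Bir(X)$, that is,
the image of a connected algebraic group acting rationally on $X$. An
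\emph{overgroup} of $G$ is a group on $X$ containing $G$. We call $G$
\emph{good} if it is contained in a maximal group on $X$, and \emph{bad}
otherwise.
\end{df}

Overgroups of bad groups are bad, and a bad group has overgroups of arbitrarily
large dimension. We shall use the following facts.

\begin{enumerate}[(R1)]
\item By Weil's theorem~\cite{weil}, a group $G$ on $X$ acts regularly on a
smooth variety birational to $X$. We call such a variety a \emph{model} of $G$,
and give $G$ the structure for which the scheme-theoretic kernel of the action
is trivial. Then the Lie algebra of $G$ embeds in the space of vector fields of
any model. Any two models share a dense $G$-stable open subset. A model $X'$ of
an overgroup $G'$ is a model of $G$. Indeed, for large $m$ the orbit map
embeds $G'$ in $(X')^m$ at a suitable general point, which shows that the
inclusion $G\subset G'$ is a morphism.

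\item The codimension of a general $G$-orbit is the transcendence degree of
$F^G$~\cite{ros}. If a connected solvable linear group $B$ acts on a variety
$Z$, then $Z$ has a dense $B$-stable open subset $Y\times\A^a\times\Gm^b$, where
$Y$ is affine, $k(Y)=k(Z)^B$, and the fibres over $Y$ are the orbits. If $B$ is
unipotent, then $b=0$. See~\cite[Theorems 1 and 2]{bri}.

\item The group $G$ has a largest connected linear subgroup $G_\aff$, the
quotient $G/G_\aff$ is an abelian variety, and $G$ is generated by $G_\aff$ and
the centre of $G$. Stabilizers of points of a model are linear~\cite{bsu}. If
$X$ is rational, then $G$ is linear~\cite[Proposition B]{bft}. A faithful action
of a torus is generically free, so the dimension of a reductive group on $X$ is
at most a number $\rho(n)$ that depends only on $n$.

\item If $G$ is connected linear and $R_u(G)\ne1$, then $G$ has a normal
subgroup $W\cong\Ga^r$, $r\ge1$, on which it acts
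linearly~\cite{mcn}, \cite[Theorem 3.3.5]{ste}. This is non-trivial only for
$p>0$.
\end{enumerate}

\subsection{Constructions of bad groups}
In both examples we fix an integer $m\ge\rho(n)$.

\begin{ex}\label{ex1}
Let $X$ be ruled and irrational. Write $F=K(t_1,\dots,t_r)$, where the $t_i$ are
algebraically independent over a subfield $K\supset k$ and $r$ is as large as
possible. Then $r\ge1$ and $K\ne k$. Choose $v\in K\setminus k$. Let $T=\Gm^r$
act by rescaling the $t_i$, and let $V\cong\Ga^{m+1}$ consist of the
translations $t_1\mapsto t_1+h(v)$, where $h$ is a polynomial of degree at most
$m$. Put $G=V\rtimes T$.
\end{ex}

\begin{ex}\label{ex2}
Let $n\ge4$, and let $E$ be a smooth affine curve of genus one with a
Weierstrass equation $z^2-\alpha(u)z+\beta(u)=0$. Put
\[
Y=\{(M,u)\in\operatorname{Mat}_2\times\A^1\mid \tr M=\alpha(u),\ \det M=\beta(u)\}.
\]
This is the smooth hypersurface $z(\alpha(u)-z)-bc=\beta(u)$ in $\A^4$, and it
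is rational. Let $X=Y\times\A^{n-3}$. The group $\PGL_2$ acts by conjugating
$M$. Let $V\cong\Ga^{m+1}$ act by adding polynomials in $u$ of degree at most
$m$ to the first coordinate on $\A^{n-3}$. Put $G=\PGL_2\times V$. The threefold
$Y$ is an open part of an Umemura quadric fibration, and the idea of using line
bundles over these fibrations is from~\cite{kol}.
\end{ex}

We shall see that these groups are bad. Our theorem says that bad groups exist
on no other varieties.

\begin{thm}\label{main}
Let $X$ be a variety over an algebraically closed field. Every connected
algebraic subgroup of $\Bir(X)$ is contained in a maximal connected algebraic
subgroup if and only if either $X$ is not ruled, or $X$ is rational and
$\dim X\le3$.
\end{thm}

The next subsection gives one test for each of the two possible outcomes.

\subsection{Tests for good and bad groups}
The first test uses the enlargement of a group by further sections of a bundle,
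as in~\cite{fong,ffz,kol}.

\begin{lem}\label{inflate}
Let $G$ be a group on $X$ with $R_u(G_\aff)\ne1$ and $F^G\ne k$. Then $G$ is not
maximal.
\end{lem}
\begin{proof}
By (R3) and (R4) there is a non-zero normal vector subgroup $W\subset G$ on
which $G$ acts linearly. Choose $f\in F^G\setminus k$ and a model on which $f$
is regular. Let $W_l$ be the space of polynomial maps $\A^1\to W$ of degree at
most $l$. Since $f$ is $G$-invariant, the formula
$\varphi\cdot x=\varphi(f(x))\cdot x$ extends the action of $G$ to an action of
$W_l\rtimes G$. For a non-zero $w\in W$, the stabilizer of the generic point in
the group $kw\cong\Ga$ is finite. Hence only finitely many $\varphi\in W_l$ with
values in $kw$ act trivially. So the image of $W_l\rtimes G$ is an overgroup of
dimension at least $l+1$, and $l$ is arbitrary.
\end{proof}

\begin{cor}
Let $G$ be a linear group on $X$ with $\dim G>\rho(n)$. If $F^{G'}\ne k$ for
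every overgroup $G'$, then $G$ is bad.
\end{cor}
\begin{proof}
The group $G'_\aff$ contains $G$, so it is not reductive. By the lemma, $G'$ is
not maximal.
\end{proof}

\begin{lem}\label{bounded}
If $G$ has a dense orbit $O$ and $H^0(O,\Theta_O)$ is finite-dimensional, then
$G$ is good.
\end{lem}
\begin{proof}
By (R1), the orbit $O$ is an open subset of a model of any overgroup $G'$. Hence
$\dim G'\le\dim H^0(O,\Theta_O)$, and an overgroup of the largest dimension is
maximal.
\end{proof}

\section{Varieties with bad groups}\label{s:neg}

\subsection{Irrational ruled varieties}
\begin{lem}\label{neg1}
The group $G$ of Example~\ref{ex1} is bad.
\end{lem}
\begin{proof}
By the Corollary to Lemma~\ref{inflate}, it is enough to show that every
overgroup $G'$ fixes $v$.

Let $B$ be a Borel subgroup of $G'_\aff$ containing $T$. Then
$F^B\subset F^T=K$, and by (R2) the field $F$ is purely transcendental over
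$F^B$. By the choice of $r$, the transcendence degree of this extension is $r$.
So $K$ is algebraic over $F^B$, and therefore $K=F^B$. The Borel subgroups
containing $T$ generate $G'_\aff$. Hence $G'_\aff$ fixes $v$.

Now let $g$ be a central element of $G'$, viewed as an automorphism of $F$.
Since it commutes with $T$, we have $g(K)=K$ and $g(t_1)=ct_1$ with $c\in K$.
Since it commutes with $t_1\mapsto t_1+1$, we have $c=1$. Since it commutes with
$t_1\mapsto t_1+v$, we have $g(v)=v$. It remains to apply (R3).
\end{proof}

\subsection{Rational varieties of dimension at least four}
\begin{lem}\label{neg2}
The group $G$ of Example~\ref{ex2} is bad.
\end{lem}
\begin{proof}
By (R2) and the Corollary to Lemma~\ref{inflate}, it is enough to show that no
overgroup $G'$ has a dense orbit. Suppose that $O$ is such an orbit. The group
$G'$ is linear, since $X$ is rational.

Let $T\subset\PGL_2$ be the diagonal torus. Its fixed locus in $X$ is
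$Z=E\times\A^{n-3}$. The projection of $E$ to the $u$-line is separable, so $M$
has distinct eigenvalues for general $u$. Thus $\PGL_2\cdot Z$ is dense in $X$,
and every dense $G$-stable open subset of $X$ meets $Z$. By (R1), the fixed
locus $O^T$ has an irreducible component birational to $Z$.

On the other hand, $O^T$ is a finite union of orbits of the centralizer $C$ of
$T$ in $G'$. We recall the reason. Let $H$ be the reduced stabilizer of a point
$o\in O$, and let $T_H$ be a maximal torus of $H$. Every point of $O^T$ can be
written as $go$ with $g^{-1}Tg\subset T_H$. The resulting homomorphisms
$T\to T_H$ are conjugate in $G'$. Hence they are conjugate under the Weyl group
of a maximal torus of $G'$ containing $T_H$, and there are finitely many of
them. Two elements $g$ that give the same homomorphism lie in one coset $Cg$.

The group $C$ is connected and linear, hence is a rational variety. So $Z$, and
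with it the curve $E$ of genus one, is dominated by a rational variety. This is
impossible.
\end{proof}

\section{Equivariant affine bundles}\label{s:aff}

In Sections~\ref{s:aff}--\ref{s:three} the variety $X$ is a rational threefold,
so all groups on $X$ are linear. An \emph{affine bundle} $P\to Y$ is a torsor
under a vector bundle $\cE$, called its \emph{linear part}. It is determined by
a class in $H^1(Y,\cE)$. It is \emph{equivariant} if $G$ acts on $P$ and $Y$ by
maps that are affine on the fibres. In this case $\cE$ is $G$-linearized.

\subsection{Orbits of normal unipotent subgroups}
\begin{lem}\label{fib}
Let $W$ be a connected normal unipotent subgroup of a group $G$ on $X$, and let
its general orbits have dimension $d\in\{1,2\}$. Then $G$ has a model $P$ with
an equivariant Zariski locally trivial fibration $\pi\colon P\to Y$ whose fibres
are $W$-orbits isomorphic to $\A^d$. If $d=1$, then $\pi$ is an equivariant
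affine bundle. If $d=2$, then $\pi$ is either an equivariant affine bundle or a
composition $P\to\Sigma\to Y$ of two equivariant affine bundles of rank one. The
varieties $Y$ and $\Sigma$ are smooth and rational.
\end{lem}
\begin{proof}
The group $G$ acts rationally on $K=F^W$. Regularize this action on a smooth
variety $Y$. Choose a model $P$ on which $\pi\colon P\to Y$ is a morphism and
all $W$-orbits have dimension $d$. By (R2) there is a dense open subset
$Y_1\subset Y$ with $\pi^{-1}(Y_1)\cong Y_1\times\A^d$, the fibres being orbits.
Replace $Y$ by the union of the sets $gY_1$, $g\in G$. They provide an atlas for
$\pi$. For $d=1$ its transition maps are necessarily affine.

Let $d=2$, and let $A\cong K[x,y]$ be the ring of functions on the generic
fibre. Consider the graph whose vertices are the subspaces $K+Kx'+Ky'$ and
$K+Kx'$, for all pairs with $A=K[x',y']$, and whose edges are the inclusions. By
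the theorem of Jung and van der Kulk~\cite{vdk}, which is valid over any field,
this graph is a tree, and the distance from $K+Kx+Ky$ to $K+Kx'+Ky'$ is bounded
in terms of the degrees of $x'$ and $y'$. The group $G$ acts on $A$ preserving
$K$, so it acts on the tree, preserving the two types of vertices. Since
$G\times P\to P$ is a morphism, the degrees of $g(x)$ and $g(y)$ are bounded for
$g\in G$. So $G$ has a bounded orbit in the tree and therefore fixes a vertex.

Choose the coordinates $x,y$ so that this vertex is $K+Kx+Ky$ or $K+Kx$, and
choose $Y_1$ so that they are fibre coordinates over $Y_1$. In the first case
the transition maps of the atlas and the action of $G$ are affine. In the second
case they have the form $(x,y)\mapsto(\alpha x+\beta,\gamma y+h(x))$, and gluing
the $x$-lines gives $\Sigma$.

Finally, $F$ is purely transcendental over $k(Y)$ and over $k(\Sigma)$. So these
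varieties are separably unirational of dimension at most two, and hence
rational~\cite{zar}.
\end{proof}

\subsection{Extension across the boundary}\label{ss:ext}
Let $G$ act on a smooth rational curve or surface $Y$. Take an equivariant
completion~\cite{sum}, resolve its singularities, and contract $(-1)$-curves. In
dimension at most two these steps are equivariant in any characteristic. We
obtain an action of $G$ on $S=\PP^1$, $\PP^2$ or a Hirzebruch surface $\FF_e$.
After the contracted curves are deleted from $Y$, it becomes a $G$-stable open
subset of $S$. An affine $Y$ remains affine. A linearized vector bundle on $Y$
extends to one on $S$: take an equivariant coherent extension~\cite{tho} and
then its double dual.

We denote by $S^+$ the open orbit of $\Aut^\circ(S)$. Thus $S^+=S$, except for
$S=\FF_e$ with $e\ge1$, when $S^+=\Tot\cO_{\PP^1}(e)$ is the complement of the
negative section. The pull-back of $\cO_{\PP^1}(c)$ to a variety over $\PP^1$ is
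written $\cO(c)$.

\begin{lem}\label{extend}
Let $Z$ be a smooth $G$-variety, $D$ an effective $G$-stable divisor, and $\cE$
a linearized vector bundle on $Z$. Let $P$ be an equivariant affine bundle over
$Y=Z\setminus D$ with linear part $\cE|_Y$. Then for all large $m$ it extends to
an equivariant affine bundle $P_m\to Z$ with linear part $\cE(mD)$, in such a
way that $P_{m+1}$ is the push-out of $P_m$. If $P$ has a section, then so does
$P_m$ for large $m$.
\end{lem}
\begin{proof}
The inclusion of $Y$ is an affine morphism, so
$H^1(Y,\cE)=\varinjlim H^1(Z,\cE(mD))$. Hence $P$ extends to some $P_{m_0}$, and
we define $P_m$, $m\ge m_0$, by push-out. In local trivializations of $P_{m_0}$,
the action of $G$ has a regular linear part, and its translation part has poles
of bounded order along $G\times D$. These poles disappear in $P_m$ for large
$m$. The same is true for the poles of a section.
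\end{proof}

\subsection{Bundles with a section}
\begin{lem}\label{split}
Let $S$ be $\PP^1$, $\PP^2$ or $\FF_e$, and let $\cE$ be a globally generated
vector bundle on $S$ such that $\Tot\cE$ is a threefold. Suppose that $\cE$ is
ample on some complete curve $C\subset S^+$. Then every connected algebraic
group acting on $\Tot\cE$ by affine bundle automorphisms has a good image in
$\Bir(\Tot\cE)$.
\end{lem}
\begin{proof}
The image is contained in $\Gamma=H^0(S,\cE)\rtimes\Aut^\circ(S,\cE)$, where
$\Aut^\circ(S,\cE)$ is the identity component of the automorphism group of the
pair. The isomorphism class of $\cE$ is invariant under $\Aut^\circ(S)$, because
$\cE$ is a line bundle on a rational surface or a sum of line bundles on
$\PP^1$. So $\Gamma$ maps onto $\Aut^\circ(S)$, and $O=\Tot\cE|_{S^+}$ is an
orbit of $\Gamma$.

The bundle $\Theta_O$ is an extension of the pull-backs of $\Theta_S$ and $\cE$.
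If $\cG$ is one of these two bundles, then the sections of its pull-back to $O$
form the space
\[
\bigoplus_{j\ge0}H^0\bigl(S^+,\cG\otimes\Sym^j\cE^\vee\bigr).
\]
For large $j$ the bundle $\cG\otimes\Sym^j\cE^\vee$ has no non-zero sections on
$C$, hence on any translate of $C$, hence on $S^+$. Each summand is
finite-dimensional. This is clear if $S^+=S$. If $S^+=\Tot\cO(e)$ with $e\ge1$,
then the bundles involved are extensions of line bundles $\cO(c)$, and
\begin{equation}\label{eq:h0}
H^0(S^+,\cO(c))=\bigoplus_{i\ge0}H^0(\PP^1,\cO(c-ie))
\end{equation}
is finite-dimensional. Now Lemma~\ref{bounded} applies to $\Gamma$.
\end{proof}

\begin{lem}\label{three}
Suppose that a model of $G$ is an equivariant affine bundle $P\to Y$ with linear
part $\cE$, and that one of the following holds:
\begin{enumerate}[(a)]
\item $Y$ is a point, or a smooth affine rational curve or surface;
\item $Y=C\times\PP^1$ is a $G$-stable open subset of $\PP^1\times\PP^1$, where
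$C\ne\PP^1$, and $\cE$ has non-negative degree on the fibres over $C$;
\item $Y$ is $\PP^2$ or $\PP^1\times\PP^1$, and $H^0(Y,\cE)\ne0$.
\end{enumerate}
Then $G$ is good.
\end{lem}
\begin{proof}
(a) If $Y$ is a point, then $G\subset\Aut(\PP^3)$, which is good by
Lemma~\ref{bounded}. Otherwise embed $Y$ in $S$ and extend $\cE$ as in
Subsection~\ref{ss:ext}. The complement of an affine open subset of a smooth
projective curve or surface supports an effective ample divisor
$D$~\cite{goo}. This divisor is $G$-stable, as $G$ is connected. Since $Y$ is
affine, $P$ has a section. By Lemma~\ref{extend}, for large $m$ the group $G$
acts on $\Tot\cE(mD)$ by affine bundle automorphisms. For large $m$ the bundle
$\cE(mD)$ is ample and globally generated, and Lemma~\ref{split} applies.

(b) Here $H^1(Y,\cE)=0$, so $P$ has a section. We argue as in (a), with $D$ the
union of the missing fibres. For large $m$ the bundle $\cE(mD)$ has bidegree
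$(m',c)$ with $m'>0$ and $c\ge0$. It is globally generated, and it is ample on
the curves $\PP^1\times\{\mathrm{pt}\}$.

(c) The bundle $\cE$ is globally generated and $H^1(Y,\cE)=0$, so $P=\Tot\cE$.
If $\cE$ is non-trivial, then Lemma~\ref{split} applies. If $\cE$ is trivial,
then $G\subset\Aut^\circ(Y\times\PP^1)$, which is good by Lemma~\ref{bounded}.
\end{proof}

\section{Computation of cohomology on Hirzebruch surfaces}\label{s:coh}

In this section $S=\FF_e$ with $e\ge1$. We have $\Pic S^+=\mathbb Z\cdot\cO(1)$
and
\[
R=\bigoplus_cH^0(S^+,\cO(c))=k[x_0,x_1,y],
\]
where $x_0,x_1$ are homogeneous coordinates on $\PP^1$ and $\deg y=e$. We write
$R_c$ for the part of degree $c$. Our aim is to show that an
$\SL_2$-equivariant affine bundle over the open orbit can be extended to $S^+$
so that it acquires new automorphisms, which cover the translations
\[
\tau_\lambda\colon y\mapsto y+\lambda x_0^e,\qquad\lambda\in k.
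\]
The classes that appear in case (1) below are those of the Umemura bundles
of~\cite{bt}, where the role of divisibility by powers of $p$ is also found. The
exceptional behaviour of $\FF_1$ in characteristic two is observed there as
well.

\subsection{Actions of $\SL_2$}
An action of $\SL_2$ on $S$ lifts uniquely to $R$, because $\SL_2$ is simply
connected and has no characters.

\begin{lem}\label{sl2}
Let $\SL_2$ act non-trivially on $S$. Then, in suitable coordinates $x_0,x_1,y$,
there is a ring homomorphism $\psi\colon R\to k[s,t]$ that is equivariant for a
Frobenius twist of the natural action on $k[s,t]$, and has one of the following
forms:
\begin{enumerate}
\item $\psi(x_0,x_1,y)=(s,t,1)$; in this case put $q=y$;
\item $p=2$, $e=1$ and $\psi(x_0,x_1,y)=(s^2,t^2,1+st)$; in this case put
$q=y^2+x_0x_1$.
\end{enumerate}
The elements $y$ and $x_0x_1$ are fixed by the diagonal torus, $q$ is invariant,
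and $S^+\setminus\{q=0\}$ is an orbit.
\end{lem}
\begin{proof}
The kernel of $\Aut^\circ(S)\to\PGL_2$ is solvable. So
$\langle x_0,x_1\rangle$ is a non-trivial module, and we can identify it with
$\langle s^\nu,t^\nu\rangle$, where $\nu$ is a power of $p$. The module
$R_e/k[x_0,x_1]_e$ is trivial, so we can choose $y$ fixed by the diagonal torus.

Let $N\subset\SL_2$ be the stabilizer of the vector $(s,t)=(1,0)$. For $u\in N$,
the weights occurring in $uy-y$ have the same sign as the weight of $x_1$. So
$uy-y$ is divisible by $x_1$, and $N$ fixes the point $(1,0,1)$ of
$\operatorname{Spec}R$. The orbit map of this point factors through
$\SL_2/N=\A^2\setminus\{0\}$. It gives an equivariant homomorphism
$\psi\colon R\to k[s,t]$ with $\psi(x_0)=s^\nu$ and $\psi(x_1)=t^\nu$, such that
$\psi(y)$ is a polynomial in $st$ with constant term $1$.

For $g\in\SL_2$ the difference $g\psi(y)-\psi(y)$ lies in $k[s^\nu,t^\nu]$ and
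is homogeneous of degree $\nu e$. The components of $\psi(y)$ of other degrees
are therefore invariant. Hence either $\psi(y)=1$, or $\psi(y)=1+\mu(st)^w$ with
$\mu\ne0$ and $2w=\nu e$. If $\nu$ divides $w$, we subtract
$\mu(x_0x_1)^{w/\nu}$ from $y$ and obtain $\psi(y)=1$. When $\psi(y)=1$, we
rename $s^\nu,t^\nu$ as $s,t$ and arrive at case (1).

If $\nu$ does not divide $w$, then $p=2$, $\nu$ is even and $e$ is odd. Rename
$s^{\nu/2},t^{\nu/2}$ as $s,t$. Then $((s+t)t)^e-(st)^e\in k[s^2,t^2]$. For
$e>1$ this polynomial contains the term $st^{2e-1}$. So $e=1$, and rescaling the
coordinates gives case (2).

In both cases $\psi$ is injective on each $R_c$ and $\psi(q)=1$. Hence $q$ is
invariant. The orbit of $(1,0,1)$ consists of all points with $q=1$ and
$(x_0,x_1)\ne(0,0)$, which proves the last assertion.
\end{proof}

\subsection{Invariant classes}
\begin{lem}\label{classes}
In the situation of Lemma~\ref{sl2}, let $\xi\in H^1(S^+,\cO(c))$ be
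$\SL_2$-invariant. Then for infinitely many $m\ge0$ the class $q^m\xi$ is
invariant under all $\tau_\lambda$.
\end{lem}
\begin{proof}
The space $H^1(S^+,\cO(c))$ is the part of degree $c$ of the local cohomology
module
\[
H^2_{(x_0,x_1)}(R)=R[(x_0x_1)^{-1}]\big/\bigl(R[x_0^{-1}]+R[x_1^{-1}]\bigr).
\]
It has the basis $y^jx_0^{-a}x_1^{-b}$, where $j\ge0$, $a,b\ge1$ and
$je-a-b=c$. We may assume that $\xi\ne0$. Since $\xi$ is fixed by the torus,
\[
\xi=\sum_a\mu_a\,y^{j_a}(x_0x_1)^{-a},\qquad j_ae=c+2a.
\]
Let $a_0$ be the largest $a$ with $\mu_a\ne0$.

The homomorphism $\psi$ induces an equivariant map $\psi_*$ to
$H^2_{(s,t)}(k[s,t])$, and $\psi_*(q^m\xi)=\psi_*\xi$. The invariant class
$\psi_*\xi$ is a combination of the classes $(st)^{-a}$. These have different
degrees, so each one that occurs is itself invariant. The substitution
$s\mapsto s+t$ sends $(st)^{-a}$ to
$\sum_{i<a}\binom{-a}{i}s^{-a-i}t^{i-a}$. So invariance implies that
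$(1+z)^a\equiv1\pmod{z^a}$, which means that $a$ is a power of $p$. Thus
\begin{equation}\label{eq:inv}
\psi_*\xi\in\bigl\langle(st)^{-a}\mid a\text{ is a power of }p\bigr\rangle.
\end{equation}

\emph{Case} (1). By \eqref{eq:inv}, every $a$ with $\mu_a\ne0$ is a power of
$p$. Multiplication by $q^m$ adds $m$ to each $j_a$. For infinitely many $m$ the
new exponent $j_{a_0}$ is divisible by $a_0$. Replace $\xi$ by $q^m\xi$ for such
an $m>0$. Then $a_0$ divides $c=j_{a_0}e-2a_0$, and so $a$ divides $j_ae$ for
every $a$ that occurs. Let $j'$ be the largest power of $p$ dividing $j_a$. Then
$ej'\ge a$. Since $(y+\lambda x_0^e)^{j_a}-y^{j_a}$ is divisible by
$x_0^{ej'}$, every term of $\xi$ is invariant under $\tau_\lambda$.

\emph{Case} (2). Put $z=st$. Then
\[
\psi_*\xi=\sum_a\mu_a(1+z)^{c+2a}z^{-2a}\pmod{k[z]}.
\]
The coefficients of $z^{-2a_0}$ and $z^{-2a_0+1}$ are $\mu_{a_0}$ and
$c\mu_{a_0}$. So $a_0$ is a power of $2$. Moreover, $a_0$ and the parity of $c$
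do not change when $\xi$ is multiplied by $q$.

If $c$ is odd, then $2a_0-1$ is also a power of $2$, and $a_0=1$. In this case
each $q^m\xi$ is a multiple of a class $y^j(x_0x_1)^{-1}$, which is invariant
under $\tau_\lambda$.

If $c$ is even, replace $\xi$ by $q^m\xi$, where $m$ is chosen so that the new
degree $c$ is divisible by $2a_0$. Let $a\le a_0$ be a power of $2$. Then $2a$
divides $c+2a$. So the class $y^{c+2a}(x_0x_1)^{-a}$ is invariant under
$\tau_\lambda$, and $\psi_*$ sends it to $z^{-2a}$. No other $a$ occurs in
$\xi$. Indeed, the largest of them would give a non-zero coefficient of
$z^{-2a}$ in $\psi_*\xi$, contrary to \eqref{eq:inv}.
\end{proof}

\subsection{Enlargement of the group}
\begin{lem}\label{enlarge}
Suppose that a model of $G$ is an equivariant affine bundle of rank one over a
$G$-stable open subset $Y$ of $S=\FF_e$, $e\ge1$. Suppose that the image
$\bar G$ of $G$ in $\Aut^\circ(S)$ is reductive and not solvable. Then $G$ has
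an overgroup $G'$ such that the general orbits of $R_u(G')$ have dimension at
least two.
\end{lem}
\begin{proof}
Extend the linear part to a linearized line bundle $\cE$ on $S$. The group
$R_u(G)$ acts trivially on $S$ and on $\cE$. Since $\Aut^\circ(S)$ has
semisimple rank one, there is a homomorphism $\SL_2\to G/R_u(G)$ whose image in
$\bar G$ is the derived group. Apply Lemma~\ref{sl2} to it. The open
$\SL_2$-orbit is $G$-stable and lies in $Y$. So we may assume that
$Y=S^+\setminus D$, where $D=\{q=0\}$.

Lemma~\ref{extend} gives equivariant bundles $P_m\to S^+$ with linear parts
$\cE(mD)$. Their classes are $\SL_2$-invariant, and each is obtained from the
previous one by multiplication by $q$. By Lemma~\ref{classes} we can choose
$P=P_m$ with linear part $\cO(c)$, $c>0$, whose class $\xi$ is invariant under
all $\tau_\lambda$. Then every $\tau_\lambda$ lifts to $P$.

Let $\Lambda$ be the abstract group of all affine bundle automorphisms of $P$
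that cover elements of $\Aut^\circ(S)$. It contains $G$. Let
$N\subset\Lambda$ consist of the elements that act on the pair $(S^+,\cO(c))$ as
substitutions $y\mapsto y+h(x_0,x_1)$. This is a normal subgroup. It contains
the lifts of the $\tau_\lambda$ and the translations by $x_0^c\in R_c$. Hence it
is transitive on the general fibre of $P\to\PP^1$, which is a surface.

It remains to embed $\Lambda$ in an algebraic group. The functions on $P$ that
are affine on the fibres over $S^+$ form an extension
\[
0\to\cO\to\cA\to\cO(-c)\to0
\]
with class $\pm\xi$. Put $V=H^0(S^+,\cA(r))$. This space is finite-dimensional
and contains $R_r$. For large $r$ it is larger than $R_r$, because
$x_0^{r-c}\xi=0$. So for large $r$ it defines a birational map from $P$ to a
non-degenerate projective variety $P'\subset\PP(V^\vee)$. The group $\Lambda$
preserves the class of $\cO(r)$, and therefore acts on $P'$ by projective
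transformations. The elements of $N$ act unipotently on $R_r$ and $R_{r-c}$,
hence on $V$.

Let $G'$ be the identity component of the closure of $\Lambda$ in
$\PGL(V^\vee)$. It is a group on $X$ and contains $G$. The identity component of
the closure of $N$ is a normal unipotent subgroup of $G'$, and its general
orbits have dimension at least two.
\end{proof}

\section{Three-dimensional case}\label{s:three}

\subsection{Possible cases}
Let $G$ be a group on the rational threefold $X$. Put $U=R_u(G)$, and let
$\delta(G)$ be the dimension of a general $U$-orbit. If $\dim G>\rho(3)$, then
$\delta(G)$ is $1$, $2$ or $3$. We examine bad groups in each of these cases,
starting with a remark used twice.

\begin{lem}\label{base}
Let $G$ be bad, and let $d=2$ in Lemma~\ref{fib}. Then $Y=\PP^1$, and $G$ acts
transitively on it.
\end{lem}
\begin{proof}
Otherwise we can shrink $Y$ to an affine $G$-stable curve. Then $\Sigma$, if it
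occurs, is affine as well. So Lemma~\ref{three}(a) applies to $P\to Y$ or to
$P\to\Sigma$, and $G$ is good.
\end{proof}

\subsection{Orbits of dimension three}
\begin{lem}\label{d3}
If $\delta(G)=3$, then $G$ is good.
\end{lem}
\begin{proof}
The dense $U$-orbit $O$ is $G$-stable. Choose $W$ as in (R4). It lies in $U$,
and its orbits in $O$ all have the same dimension $d\ge1$.

If $d=3$, then $W$ is transitive on $O$. Being commutative, it has trivial
scheme-theoretic stabilizers, so $O\cong W$. The stabilizer in $G$ of the origin
acts on $W$ by conjugation, hence linearly. So $G$ acts by affine
transformations, and Lemma~\ref{three}(a) applies.

If $d\le2$, apply Lemma~\ref{fib} to $W$. The group $U$ has a dense orbit in
$Y$. This orbit is $G$-stable, and it is affine by (R2). We replace $Y$ by it.
Then $G$ is good by Lemma~\ref{three}(a) if $d=1$, and by Lemma~\ref{base} if
$d=2$.
\end{proof}

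\subsection{Orbits of dimension one}
\begin{lem}\label{d1}
If $G$ is bad and $\delta(G)=1$, then $G$ has an overgroup $G'$ with
$\delta(G')=2$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{fib} to $U$. We obtain an affine bundle $P\to Y$ of rank one,
and we embed $Y$ in $S=\PP^2$ or $\FF_e$ as in Subsection~\ref{ss:ext}. The
group $U$ acts by translations along the fibres. So the linear part $\cE$ has a
non-zero section over $Y$, and the image $\bar G$ of $G$ in $\Aut^\circ(S)$ is
reductive. We are free to replace $Y$ by any dense $G$-stable open subset.

If $\bar G$ were solvable, we could make $Y$ affine by (R2), and $G$ would be
good by Lemma~\ref{three}(a). So $\bar G$ is not solvable. In particular, if
$S=\PP^1\times\PP^1$, then $\bar G$ has no fixed point. If $S=\PP^2$ and
$\bar G$ has a fixed point, we blow it up and pass to $\FF_1$.

Suppose that $S$ is $\PP^2$ or $\PP^1\times\PP^1$ and there are no fixed points.
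If $\bar G$ is transitive on $S$, then $Y=S$ and Lemma~\ref{three}(c) applies.
Otherwise some closed orbit is a curve, and we delete it from $Y$. Since there
are no fixed points, $S\setminus Y$ is a non-empty union of curves. Either this
divisor is ample, and then Lemma~\ref{three}(a) applies, or it consists of
fibres of one projection of $\PP^1\times\PP^1$. In the latter case
Lemma~\ref{three}(b) applies, because $\cE$ has a non-zero section. Each time we
find that $G$ is good, which is not the case.

Thus $S=\FF_e$ with $e\ge1$. Lemma~\ref{enlarge} gives an overgroup $G'$ with
$\delta(G')\ge2$. It is bad, so $\delta(G')=2$ by Lemma~\ref{d3}.
\end{proof}

\subsection{Orbits of dimension two}
\begin{lem}\label{d2}
Let $G$ be bad and $\delta(G)=2$. Then $G$ has a dense orbit $P$, with an
equivariant fibration $\pi\colon P\to\PP^1$ by $U$-orbits, of one of the
following types:
\begin{enumerate}[(A)]
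\item $\pi$ is an equivariant affine bundle with linear part
$\cO(a)\oplus\cO(a)$;
\item $\pi$ is a composition of equivariant affine bundles
$P\to\Sigma\to\PP^1$, where $\Sigma=\Tot\cO(e)$ with $e\ge1$, and the linear
part of $P\to\Sigma$ is $\cO(c)$.
\end{enumerate}
The dimension of $G$ is bounded in terms of $a$ in type \textup{(A)}, and in
terms of $e$ and $c$ in type \textup{(B)}.
\end{lem}
\begin{proof}
Apply Lemmas~\ref{fib} and~\ref{base} to $U$. They show that $P$ is an orbit. If
$\pi$ is an affine bundle with linear part $\cO(a)\oplus\cO(b)$ and $a>b$, then
the subbundle $\cO(a)$ is $G$-stable. Dividing by it, we write $\pi$ as a
composition of two affine bundles of rank one. So, apart from type (A), we have
a composition $P\to\Sigma\to\PP^1$. Denote the linear parts of its two steps by
$\cO(c)$ and $\cO(e)$. The group $U$ acts on the fibres of $\Sigma$ by
translations, and transitively. Hence $e\ge0$ and $\Sigma\cong\Tot\cO(e)$.

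Suppose that $e=0$, so that $\Sigma=\A^1\times\PP^1$. If $c\ge0$, then $G$ is
good by Lemma~\ref{three}(b). If $c<0$, then $H^0(\Sigma,\cO(c))=0$, so no
non-trivial element of $U$ acts trivially on $\Sigma$. But $U$ acts on $\Sigma$
through the one-dimensional group of translations of $\A^1$. This contradicts
$\delta(G)=2$. Thus $e\ge1$.

In type (A) we have $\dim G\le3+4+2\dim H^0(\PP^1,\cO(a))$. In type (B) all
regular functions on $\Sigma$ are constant, and so
\[
\dim G\le\dim\Aut(\FF_e)+1+\dim H^0(\Sigma,\cO(c)).
\]
The last term is finite by \eqref{eq:h0}.
\end{proof}

\begin{lem}\label{nobad}
There are no bad groups on a rational threefold.
\end{lem}
\begin{proof}
Suppose that there is one. It has overgroups of arbitrarily large dimension, and
they are all bad. By Lemmas~\ref{d3} and~\ref{d1} we can construct an infinite
chain $G_1\subsetneq G_2\subsetneq\cdots$ of bad groups with $\delta(G_i)=2$.
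Put $U_i=R_u(G_i)$, and let $\pi_i\colon P_i\to\PP^1$ be given by
Lemma~\ref{d2}. By (R1), the orbit $P_1$ is an open subset of each $P_i$.

We claim that $P_1=P_i$ and that the two fibrations coincide. Suppose first that
$G_1$ fixes a point of the base of $\pi_i$. Then $P_1$ lies in the affine
$G_1$-variety $\pi_i^{-1}(\A^1)$. For a unipotent group acting on an affine
variety, every invariant rational function is a quotient of invariant regular
functions. But $F^{U_1}\ne k$, whereas the $U_1$-invariant regular functions on
$P_1$ come from $\PP^1$ and are constant. This is a contradiction.

So $G_1$ maps onto the automorphism group of the base of $\pi_i$, and $U_1$ acts
trivially on this base. Hence $F^{U_i}\subset F^{U_1}$. Both fields have
transcendence degree one and are algebraically closed in $F$, so they are equal.
Thus each fibre of $\pi_1$ is open in the corresponding fibre of $\pi_i$. It is
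also closed there, being an orbit of a unipotent group in an affine variety.
This proves the claim.

Write $\pi\colon P\to\PP^1$ for the common fibration and $\Theta_\pi$ for its
relative tangent bundle. Since $\pi$ is a Zariski locally trivial
$\A^2$-fibration, $\Pic P=\mathbb Z\cdot\cO(1)$. Let
$\det\Theta_\pi=\cO(\kappa)$. If $G_i$ has type (A), then $2a_i=\kappa$. If it
has type (B), then $e_i+c_i=\kappa$, and the tangent bundle to the fibres of
$P\to\Sigma_i$ is a $G_1$-stable line subbundle $L_i\subset\Theta_\pi$
isomorphic to $\cO(c_i)$.

Since $G_1$ is transitive on $P$, two $G_1$-stable line subbundles of
$\Theta_\pi$ either coincide or are complementary at every point. So, if one of
them is denoted by $L$, every other one is isomorphic to $\Theta_\pi/L$. Hence
the $c_i$ take at most two values, and so do the $e_i$. By Lemma~\ref{d2} the
dimensions of the groups $G_i$ are bounded. This is impossible for a strictly
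increasing chain of connected groups.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Suppose that $X$ is not ruled. By (R2) there are no non-trivial connected
solvable linear groups on $X$, and hence no non-trivial connected linear ones.
By (R3) every group on $X$ is an abelian variety acting with finite stabilizers.
Its dimension is at most $n$, so all groups on $X$ are good.

Suppose that $X$ is rational and $n=1$ or $2$. By Subsection~\ref{ss:ext}, every
group on $X$ is contained in $\Aut^\circ(S)$, where $S$ is $\PP^1$, $\PP^2$ or
$\FF_e$. The space $H^0(S^+,\Theta_S)$ is finite-dimensional, by \eqref{eq:h0}
when $S^+\ne S$. So $\Aut^\circ(S)$ is good by Lemma~\ref{bounded}. The case of
a rational threefold is Lemma~\ref{nobad}.

Every remaining variety is either ruled and irrational, or rational of dimension
at least four. It carries a bad group by Lemma~\ref{neg1} or by
Lemma~\ref{neg2}.\hfill\qed

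\appendix
\section{Summary of results}

The table holds over every algebraically closed field. The integer $m$ is at
least $\rho(n)$, and $r$ is the largest number such that $X$ is birational to a
product with $\PP^r$.

\begin{center}
\begin{tabular}{l|l|l}
$X$ & property (M) & a group in no maximal one\\ \hline
not ruled & holds & \\
rational, $n\le3$ & holds & \\
rational, $n\ge4$ & fails & $\PGL_2\times\Ga^{m+1}$ (Example~\ref{ex2})\\
ruled and irrational & fails & $\Ga^{m+1}\rtimes\Gm^r$ (Example~\ref{ex1})
\end{tabular}
\end{center}

\end{document}
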